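\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{conj}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Nm}{\mathrm N}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}\newcommand{\cJ}{\mathcal J}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cN}{\mathcal N}
\newcommand{\ff}{\mathfrak f}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
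\newcommand{\fu}{\mathfrak u}\newcommand{\fr}{\mathfrak r}\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\ev}{ev}

\title{$P$-adic $L$-functions of arbitrary slope for $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over a totally real field. Given any refinement of $\Pi$ at $p$ along a middle parabolic, of slope $r$, we construct a $p$-adic distribution of order $r$ interpolating the critical $L$-values in the corresponding critical region, with the predicted factors at $p$ and $\infty$. There is no hypothesis on the slope, the weight or the ramification, and $\Pi$ need not be self-dual. We also bound these distributions uniformly in the tame conductor of the twist.

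The construction pairs $\Pi$ with the topological polylogarithm inside the Bump--Friedberg integral. We prove that the resulting archimedean integral is non-zero by identifying it, through Stokes' theorem, with a multiple of the analogous integral for $\GL_{n-1}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Coates and Perrin-Riou \cite{CPR,Coa} predict that the critical $L$-values of an ordinary motive are interpolated by a $p$-adic measure. Panchishkin \cite{Pan} extended the prediction to non-ordinary motives. The measure then becomes a distribution, whose growth is governed by the gap between the Newton and Hodge polygons.

For a regular algebraic cuspidal automorphic representation (RACAR) of $\GL_3(\A_\Q)$, Loeffler and Williams \cite{LW} settled the case of slope zero. Dimitrakopoulou and Rockwood \cite{DR} have recently treated regular refinements of small slope for the same group. We prove the existence statement for every $n$, every totally real field and every slope.

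Removing the slope condition matters for the scope of the result. A general RACAR is not known to have a single ordinary prime, but it has refinements at every unramified prime.

\subsection{Our results}\label{sec:results}
Let $F$ be totally real of degree $d$, with adeles $\A$. Fix a prime $p$ and embeddings of $\overline\Q$ into $\C$ and $\overline\Q_p$. Let $\psi$ be the character of $\A/F$ which is $e^{2\pi ix}$ at each real place. Let $\Pi$ be a RACAR of $\GL_n(\A)$, $n\ge2$, of weight $\lambda=(\lambda_{v,1}\ge\dots\ge\lambda_{v,n})_{v\mid\infty}$.

Choose $a\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$, and put
\[
s_a=a-\tfrac{n-1}2,\qquad J=\{j\in\Z:-\lambda_{v,a}\le j\le-\lambda_{v,a+1}\text{ for all }v\}.
\]
Let $\Crit_a(\Pi)$ be the set of Hecke characters $\chi=\eta|\cdot|^j$, with $\eta$ of finite order and $j\in J$, such that $s_a$ is critical for $L(\Pi\times\chi,s)$. The last condition is empty for even $n$. For odd $n$ it prescribes the sign $\sgn\chi=((-1)^j\eta_v(-1))_v$, and the two choices of $a$ give the two halves of the critical strip. Every critical value of a finite-order twist of $\Pi$ arises in this way.

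A \emph{refinement} $\sigma$ is a choice, for each $\fp\mid p$, of an irreducible subrepresentation $\sigma_\fp\otimes\sigma'_\fp$ of the normalised Jacquet module of $\Pi_\fp$ for the upper-triangular parabolic of type $(a,n-a)$. Writing $\omega$ for central characters, its \emph{slope} is
\[
r=\sum_{\fp\mid p}v_p\big(\omega_{\sigma_\fp}(p)\big)+\sum_{v\mid\infty}\sum_{i=1}^a\Big(\lambda_{v,i}+\tfrac{n+1}2-i\Big).
\]
This is the valuation of an eigenvalue of the integrally normalised $U_p$-operator. Thus $r\ge0$, with equality in the nearly ordinary case. For an ideal $\ff$ prime to $p$, define
\begin{gather*}
e_\infty(\chi)=\prod_{v\mid\infty}\prod_{i=1}^a\frac{\Gamma(k_{v,i})}{(2\pi i)^{k_{v,i}}},\qquad k_{v,i}=\lambda_{v,i}+a+1-i+j,\\
\cL_\ff(\chi)=e_\infty(\chi)\cdot\frac{L^{(p\ff)}(\Pi\times\chi,s)}{\prod_{\fp\mid p}\gamma(\sigma_\fp\times\chi_\fp,\psi_\fp,s)}\bigg|_{s=s_a}.
\end{gather*}
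Here $L^{(p\ff)}$ omits the factors at $p\ff\infty$; the proof shows that the quotient is holomorphic at $s_a$. Let $\cG_\ff$ be the narrow ray class group of conductor $\ff p^\infty$, and $\widehat\chi$ the $p$-adic character attached to $\chi$. We drop $\ff$ when it is trivial. The automorphic form of the conjectures above is as follows.

\begin{conj}
There are periods $\Omega^\epsilon\in\C^\times$, indexed by signs $\epsilon$, and a distribution $L_p(\Pi,\sigma)$ of order $r$ on $\cG$, such that for all $\chi\in\Crit_a(\Pi)$ unramified outside $p\infty$,
\[
\int_{\cG}\widehat\chi\;dL_p(\Pi,\sigma)=\frac{\cL(\chi)}{\Omega^{\sgn\chi}}\in\overline\Q .
\]
If $n$ is odd, $L_p(\Pi,\sigma)$ vanishes on characters of non-critical sign.
\end{conj}

\begin{thmintro}\label{thmA}
The conjecture holds for all $F$, $n$, $p$, $\Pi$, $a$ and $\sigma$.
\end{thmintro}

Applying Theorem \ref{thmA} to twists of $\Pi$ gives no relation between different tame characters. The next result supplies congruences between them. The norm $\|\cdot\|_r$ is defined in \S\ref{sec:dist}.

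\begin{thmintro}\label{thmB}
Let $a=\lceil n/2\rceil$. There are a finite set $S$ of primes and a constant $C$ with the following property. For every $\ff$ prime to $p$ and $S$, there is a distribution $L_{p,\ff}$ on $\cG_\ff$ with $\|L_{p,\ff}\|_r\le C$ and
\[
\int_{\cG_\ff}\widehat\chi\;dL_{p,\ff}=\frac{\cL_\ff(\chi)}{\Omega^{\sgn\chi}}\in\overline\Q
\]
for all $\chi\in\Crit_a(\Pi)$ of conductor dividing $\ff p^\infty$. The periods are those of Theorem \ref{thmA}.
\end{thmintro}

The interpolation formula determines $L_p(\Pi,\sigma)$ if $r<1$, and determines its restriction to the cyclotomic line if $r<\#J$ \cite{AV,Vis}. For $r\ge\#J$ it cannot do so, and we do not single out a preferred distribution. We prove algebraicity over $\overline\Q$ only, and do not compare our periods with motivic ones.

\subsection{The integral and its interpolation}
For $n=3$, the Rankin--Selberg integral used in \cite{LW} is a case of the Bump--Friedberg integral \cite{BF}. The latter is taken over $H=\GL_{\lceil n/2\rceil}\times\GL_{\lfloor n/2\rfloor}$, contains a mirabolic Eisenstein series, and represents the product of the standard and exterior square $L$-functions. For every $n$, the lowest cuspidal degree and the degree of the mirabolic Eisenstein class add up to the dimension of the cycle attached to $H$. So the integral is a cup product, and the Eisenstein class in it is integral by \cite{BKL}. We keep the exterior square factor fixed at the edge of its critical strip, where it is non-zero.

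At each finite level we construct one integral measure which sees all $j\in J$ at once (\S\ref{sec:measure}). Its values are computed in \S\S\ref{sec:global}--\ref{sec:local}; the factor at $p$ comes from the Godement--Jacquet functional equation for $\sigma_\fp$. These measures give the bounds needed to build a distribution of order $r$. We never lift $\Pi$ to overconvergent cohomology, so no non-criticality condition appears.

\subsection{The factor at $\infty$}
We must show that the archimedean integral is a \emph{non-zero} constant multiple of $e_\infty(\chi)$. The dependence on $j$ follows from Cartan's homotopy formula and the Capelli identity. At the end of the critical range the same homotopy acquires a boundary term. We show that this term is a non-zero multiple of the integral for $\GL_{n-1}$, and conclude by induction (\S\ref{sec:infinity}).

\subsection{Relation to previous literature}
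The strategy of combining integral Eisenstein classes with an open orbit on a flag variety is that of \cite{LW}, which builds on Mahnkopf's work \cite{Mah}. Congruences between branching vectors are the key to \cite{DR}, and \S\ref{sec:measure} uses a form of that idea. For representations with a Shalika model, $p$-adic $L$-functions were constructed in \cite{AG,DJR,BDW}, and the link between linear periods and Godement--Jacquet integrals goes back to \cite{FJ}. Archimedean non-vanishing and period relations for $\GL_n\times\GL_{n-1}$ are due to Sun \cite{Sun} and Li--Liu--Sun \cite{LLS}, by other methods. Local Bump--Friedberg integrals are also the subject of the recent preprint \cite{LBF}, which we do not use and which may overlap with our local computations.

\section{Preliminaries}

Until \S\ref{sec:duality} we take $a=\lceil n/2\rceil$, and put $m=\lfloor n/2\rfloor$ and $q=\lfloor n^2/4\rfloor$. Let $G=\GL_n$, with upper-triangular Borel subgroup $B$ and unipotent radical $N$. Put $\cO_p=\cO_F\otimes\Z_p$, and let $\Nm$ be the norm from $F$ to $\Q$. We write $\cO$ for the integers of a sufficiently large finite extension of $\Q_p$.

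\subsection{Characters and distributions}\label{sec:dist}
For $\chi=\eta|\cdot|^j$ put $\widehat\chi(x)=\chi(x)\Nm(x_\infty)^{-j}\Nm(x_p)^j$, and let $\cN=\widehat{|\cdot|}$. Let $\Gamma_\beta$ denote the image of $1+p^\beta\cO_p$ in $\cG$ or $\cG_\ff$. Fix $\beta_0\ge2$ such that $\Gamma_{\beta_0}\subset\cG$ is torsion-free. On each of its cosets choose analytic coordinates $x=(x_1,x_2,\dots)$, with $x_1$ an affine function of $\cN$, in which the cosets of $\Gamma_\beta$ are the balls of radius $p^{-\beta}$. Pull these back to $\cG_\ff$.

A function $\varphi$ on $\cG_\ff$ is \emph{$\beta$-analytic} if on each coset $b\Gamma_\beta$ it is a convergent power series in $p^{-\beta}(x-x(b))$. Let $\|\varphi\|_\beta$ be the largest absolute value of a coefficient. A distribution $\mu$ has \emph{order $r$} if $|\mu(\varphi)|\le Cp^{r\beta}\|\varphi\|_\beta$ for all $\beta\ge\beta_0$ and all such $\varphi$. The least such $C$ is $\|\mu\|_r$.

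The next lemma is a variant of the criterion of \cite{AV,Vis} with no restriction on $r$.

\begin{lemma}\label{lem:extend}
Let $\mathcal M$ be a function on the characters $\eta\cN^j$ of $\cG_\ff$ with $j\in J$. Suppose that for each $\beta\ge\beta_0$, some $\cO[1/p]$-valued measure of norm at most $Cp^{r\beta}$ agrees with $\mathcal M$ whenever $\eta$ is trivial on $\Gamma_\beta$. Then $\mathcal M$ is interpolated by a distribution $\mu$ with $\|\mu\|_r\le C'C$, where $C'$ is independent of $\ff$ and $\cO$.
\end{lemma}

\begin{proof}
After twisting, assume $\min J=0$. Choose a point $b_A$ in each coset $A$ of each $\Gamma_\beta$. The hypothesis defines $\mu$ on functions which are locally polynomials in $x_1$ of degree $<\#J$. For the corresponding multi-indices $\mathbf i$, it gives
\begin{equation}\label{eq:moments}
y_A:=\mu\big(1_A\cdot(x-x(b_A))^{\mathbf i}\big)=O(Cp^{\beta(r-|\mathbf i|)}).
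\end{equation}

We adjoin further multi-indices one at a time, in order of increasing degree. For a new $\mathbf i$, we must choose the $y_A$ so that $y_A-\sum_{A'}y_{A'}=z_A$, where $A'$ runs over the cosets of $\Gamma_{\beta+1}$ in $A$. Here $z_A$ is determined by lower moments through the binomial theorem, and satisfies the bound in \eqref{eq:moments}.

If $|\mathbf i|>r$, let $y_A$ be the convergent sum of the $z_{A''}$ over all cosets $A''\subseteq A$, of all levels. If $|\mathbf i|\le r$, put $y_A=0$ at level $\beta_0$, and recursively assign $y_A-z_A$ to one $A'$ and $0$ to the others. In the second case the bound is non-decreasing in $\beta$, so \eqref{eq:moments} holds in both cases.

After finitely many steps, $\mu$ is defined in all degrees $\le R$, for an integer $R\ge\max(r,\#J)$. Define $\mu(\varphi)$ as the limit of its values on the piecewise Taylor polynomials of $\varphi$ of degree $R$. If $\|\varphi\|_{\beta_1}\le1$, the values at levels $\beta\ge\beta_1$ and $\beta+1$ differ by $O(Cp^{r\beta-(R+1)(\beta-\beta_1)})$. So the limit exists and has the required bound.
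\end{proof}

\subsection{Cohomological representations}\label{sec:coh}
Realise the algebraic representation $V_\lambda$ as the regular functions on $G$ with $f(\bar bg)=\lambda(\bar b)f(g)$ for lower-triangular $\bar b$, under right translation. Its dual is spanned by the evaluations $\ev_x$, and $g\cdot\ev_x=\ev_{xg^{-1}}$.

Consider one real place. Suppose $\lambda_i+\lambda_{n+1-i}=w$ for $i\le m$; for odd $n$ we impose no further condition on the middle entry. Put $l_i=\lambda_i+\frac{n+1}2-i$ and
\begin{equation}\label{eq:pi}
\pi=D(l_1,l_n)\times\dots\times D(l_m,l_{n+1-m})\times|\cdot|^{l_a}\sgn^e,
\end{equation}
omitting the last factor for even $n$. Here $D(l,l')$ is the essentially discrete series with parameter induced from $z^l\bar z^{l'}$. The representation $\pi$ is generic, and irreducible by \cite{SV}. By \cite[III.3.3]{BW}, the group $H^\bullet(\fg,\mathrm{SO}(n)\R_{>0};\pi\otimes V_\lambda^\vee)$ begins in degree $q$. In that degree it is a line if $n$ is odd. If $n$ is even, it is the sum of two lines on which $\mathrm O(n)$ acts with opposite signs.

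Each $\Pi_v$ has the form \eqref{eq:pi}, with $w$ independent of $v$, and $\lambda_{v,a}=w/2$ for odd $n$ \cite{Clo}. Put
\[
Y_G(K)=G(F)\backslash G(\A)/KK_\infty^\circ\R_{>0},
\]
with $\R_{>0}$ embedded diagonally in the centre. Choose at each $v$ a cocycle of degree $q$ which is an $\mathrm O(n)$-eigenvector and has non-zero class. Each $\varphi\in\Pi_f^K$ then gives a rapidly decreasing closed form, and a class $[\varphi]\in H_c^{dq}(Y_G(K),V_\lambda^\vee(\C))$. By \cite{Clo}, $\Pi_f$ has a $\overline\Q$-structure, and there is $\Theta\in\C^\times$ such that $[\varphi]/\Theta$ is algebraic whenever $\varphi$ is.

\section{The subgroup $H$}

\subsection{Notation}
Let $M_1$ and $M_2$ be the spans of the odd and the even standard basis vectors $e_i$, and let
\[
H=\GL(M_1)\times\GL(M_2),\qquad H'=H\cap\GL_{n-1},\qquad \nu(h)=\det h_1/\det h_2 .
\]
Put $N_H=N\cap H$ and $N_{H'}=N\cap H'$. Write $M_*$ for the summand containing $e_n$, and $h_*$ for the corresponding component of $h$. In both parities $\dim M_*=a$.

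Let $\fu=\Hom(M_2,M_1)$, the space of $a\times m$ matrices. Let $P=H\exp(\fu)$, with opposite parabolic $P^-$. The permutation matrix $g_0$ which moves the odd rows to the top conjugates $P$ to the standard parabolic of type $(a,m)$. For $X\in\fu$ and $z\in M_*$, we write $(X,z)$ for the $a\times a$ matrix obtained by appending the column $z$ if $n$ is odd, and for $X$ itself if $n$ is even. Define $X_0$ by $(X_0,e_n)=1$.

\subsection{Branching laws}
We work at one embedding of $F$, with $\lambda$ as in \S\ref{sec:coh}. Let $g_i$ be the rows of $g$, and $\theta=\mathrm{diag}(1,-1,1,\dots)$. Define:
\begin{itemize}
\item $\delta_i(g)=\det(g_1,\dots,g_i,g_1\theta,\dots,g_{n-i}\theta)/\det g$;
\item $\Delta_1(g)$, the minor on the first $a$ rows and the odd columns;
\item $\Delta_2(g)$, the minor on the first $m$ rows and the even columns;
\item $\Delta(g,z)$, equal to $\Delta_2(g)$ for even $n$, and to the determinant of the first $a$ rows of $(ge_2,ge_4,\dots,ge_{2m},gz)$ for odd $n$.
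\end{itemize}
For $-\lambda_a\le j\le-\lambda_{a+1}$ put
\begin{equation}\label{eq:fj}
f_j(\cdot,z)=\prod_{i<m}\delta_i^{\lambda_i-\lambda_{i+1}}\cdot\Delta_2^{\lambda_m-\lambda_a}\,\Delta_1^{-\lambda_{a+1}-j}\,\Delta(\cdot,z)^{\lambda_a+j}\,{\det}^{\lambda_{a+1}}.
\end{equation}
Comparing weights shows that $f_j(\cdot,z)\in V_\lambda$, and that
\begin{equation}\label{eq:equiv}
f_j(gh^{-1},h_*z)=\xi_j(h)f_j(g,z),\qquad \xi_j(h)=\nu(h)^j(\det h_2)^{-w}.
\end{equation}
It is homogeneous in $z$ of degree $k$, where $k=\lambda_a+j$ for odd $n$ and $k=0$ for even $n$. Globally, $f_j$ and $\xi_j$ denote the products over all embeddings.

Let $\partial_X$ be the matrix $(E_{2i-1,2l})$ of root vectors in $\fu$, and let $D=\det(E_{2i-1,2l})_{i,l\le m}$.

\begin{lemma}\label{lem:capelli}\leavevmode
\begin{enumerate}
\item[(i)] We have $\det(\partial_X,\partial_z)f_j=b(j)f_{j-1}$, where $b(j)=\prod_{i\le a}(\lambda_i+j+a-i)$. For $j=-\lambda_a$ the right side means $0$.
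\item[(ii)] Let $n$ be even and $f=f_{-\lambda_a}$. Then
\[
D\big|_{X=0}\big[\Delta(ge^{tX})f(ge^X)\big]=Q(t)\Delta_1(g)f(g),
\]
where $Q\ne0$ is a polynomial with non-negative coefficients and $Q(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to evaluate at $g=g_0he^X$, since these points are dense in the flag variety. There
\begin{equation}\label{eq:cell}
\Delta_1=\det h_1,\qquad \Delta/\Delta_1=\det(X,z).
\end{equation}
Moreover $\delta_i$ is a constant times the upper right $i\times i$ minor of $h_1Xh_2^{-1}$, and $\Delta_2/\det h_2$ is this minor for $i=m$. So for fixed $h$ we have $f_j=R(X)\det(X,z)^{\lambda_a+j}$. Here $R$ is independent of $j$, and lies in the irreducible $\GL_a\times\GL_a$-submodule of polynomials on $a\times a$ matrices indexed by the partition $(\lambda_i-\lambda_a)_{i\le a}$. Part (i) is now the Capelli identity \cite{HU}.

For (ii), use Laplace expansion and Cayley's identity for the minors of $\partial_X$ applied to $\det X$. The left side becomes
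\[
\det h_1\sum_{i=0}^m i!\,t^i\sum_{|I|=|I'|=m-i}X_{II'}\,\partial_{II'}f,
\]
where the subscripts denote minors. Each inner operator commutes with $\GL_m\times\GL_m$, so acts on $f$ by a scalar. This scalar is non-negative, because $\partial_{II'}$ is adjoint to $X_{II'}$ for the Fischer inner product. It is $1$ for $i=m$, and $0$ for $i=0$ by (i).
\end{proof}

\section{Eisenstein series and classes}

Put $Y_H(K_H)=H(F)\backslash H(\A)/K_HK_{H,\infty}^\circ\R_{>0}$. For neat $K_H$ this is an oriented manifold of dimension $dq+da-1$.

For a Schwartz function $\Phi$ on $M_*(\A_f)$, put $\check\Phi(e)=\int\Phi(z)\psi(-ez)\,dz$, where $e$ is a row vector. A point $h_\infty$ gives the Euclidean norm $\|h_\infty^{-1}z\|$ on $M_*\otimes\R\cong\R^{da}$. For $0\ne e\in M_*^\vee(F)$, let $z(e)$ be the shortest vector on the hyperplane $\mathrm{Tr}(ez)=1$. Regard it as a function of $h_\infty$, and let $\upsilon(e)$ be the pullback along it of $\sum_i(-1)^{i-1}z_i\,dz_1\cdots\widehat{dz_i}\cdots dz_{da}$. For $l\ge0$ define the $\mathrm{Sym}^l$-valued form
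\begin{equation}\label{eq:eis}
\Eis^l_\Phi=\frac{(da+l-1)!}{(2\pi i)^{da+l}}\,|\det h_{*,f}|\sum_{e\ne0}\check\Phi(eh_f)\,z(e)^l\,\upsilon(e)\,\|eh_\infty\|^{-s}\Big|_{s=0}.
\end{equation}
We always assume $\Phi=\Phi^p\Phi_p$ with $\Phi^p(0)=\check\Phi^p(0)=0$. The series is then entire in $s$ and of moderate growth, by Poisson summation.

The following is due to Beilinson--Kings--Levin \cite{BKL}, extending work of Nori \cite{Nori}. We recall the computation because the constants matter.

\begin{proposition}\label{prop:eis}
Let $\Phi^p$ be $K_H^p$-invariant with algebraic $p$-integral values, and let $K_{H,p}\subset H(\cO_p)$. There is a class
\[
\mathcal E\in H^{da-1}\big(Y_H(K_H),\mathrm{Meas}(M_*(\cO_p),\cO)\big)
\]
with the following property. For every locally constant $\overline\Q$-valued $\Phi_p$ on $M_*(\cO_p)$, the moment $\int\Phi_p(z)z^l\,d\mathcal E$, taken at a level fixing $\Phi_p$, is an algebraic class represented by $c_F\Eis^l_\Phi$. Here $c_F\ne0$ depends only on $F$ and $a$.
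\end{proposition}

\begin{proof}
On each component of $Y_H$, the function $\Phi^p(-z)$ gives a divisor of degree zero on a family of real tori $\R^{da}/\Lambda$. It is supported on non-zero torsion points of order prime to $p$. By \cite[\S1]{BKL}, there is a unique class with this residue on the complement of the divisor, with coefficients in the logarithm sheaf. Let $\mathcal E$ be its pullback along the zero section.

The $p$-adic logarithm sheaf is the direct image of the one on $\R^{da}/p^\beta\Lambda$. By uniqueness, the part of $\mathcal E$ on a coset $z_0+p^\beta M_*(\cO_p)$, with $z_0\in\Lambda$, is the value at $z_0$ of the corresponding class on that torus. Its moments are defined over $\overline\Q$, since the construction commutes with extension of scalars.

Over $\C$, the logarithm sheaf is $\prod_l\mathrm{Sym}^l$ with connection $\nabla=d-dx$, where $x$ is the fibre coordinate. Let $\iota$ be contraction with $z(e)$. On the Fourier mode $e^{2\pi i\mathrm{Tr}(ex)}$, the operator $\nabla\iota+\iota\nabla$ equals $2\pi i-z(e)+\mathsf n$, where $\mathsf n$ is the nilpotent derivation $dx_i\mapsto dz(e)_i$. So a primitive of this mode times $dx_1\cdots dx_{da}$ is obtained by applying $\iota\,(2\pi i-z(e)+\mathsf n)^{-1}$. Its component free of $dx$ is
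\[
\pm(da-1)!\;e^{2\pi i\mathrm{Tr}(ex)}\,\upsilon(e)\,(2\pi i-z(e))^{-da},
\]
with a sign depending only on $da$.

Summing against the Fourier coefficients of the divisor gives a current with the required residue. Inserting $\|eh_\infty\|^{-s}$ amounts to applying a holomorphic family of pseudodifferential operators. Hence, away from the divisor, this current is smooth and is given by analytic continuation to $s=0$. Now put $x=z_0$, use $e^{2\pi i\mathrm{Tr}(ez_0)}=\psi_p(-ez_0)$, and expand in $z(e)$. The $l$-th moment is $l!$ times the component of degree $l$, which gives \eqref{eq:eis}.
\end{proof}

\section{Constructing the measures}\label{sec:measure}

Fix a Hecke character $\chi'=\eta'|\cdot|^{-w}$, with $\eta'$ of finite order and unramified at $p$. Put
\[
\xi(h)=\chi(\nu(h))\chi'(\det h_2),\qquad \xi^\circ(h)=\xi(h)\xi_j(h_\infty)^{-1}.
\]
Let $K=K^pK(p^c)$ be neat, where $K(p^c)$ is the principal congruence subgroup and $c\ge1$. Let $\cV\subset V_\lambda^\vee$ be the $\cO$-lattice spanned by the $\ev_x$ with $x\in g_0K(p^c)$, and let $\phi\in H_c^{dq}(Y_G(K),\cV)$.

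Let $\tau=(p,1)\in H(F\otimes\Q_p)$ and $\lambda(\tau)=\prod_v p^{\lambda_{v,1}+\dots+\lambda_{v,a}}$. For $\beta\ge0$ put
\[
u_\beta=e^{-X_0}\tau^\beta,\qquad K_{H,\beta}=\{h\in H\cap K(p^c):h_1X_0h_2^{-1}\equiv X_0\bmod p^{c+\beta}\}.
\]
Then $K_{H,\beta}\subset u_\beta K(p^c)u_\beta^{-1}$. As $H\cap K(p^c)$ is transitive on $X_0+p^c\fu(\cO_p)$, we have
\begin{equation}\label{eq:index}
[K_{H,0}:K_{H,\beta}]=p^{\beta dam}.
\end{equation}

For even $n$, fix a $K_{H,0}$-invariant, locally constant $\Phi_p$ on $M_*(\cO_p)$ with algebraic $p$-integral values. For odd $n$, take
\begin{equation}\label{eq:Phip}
\Phi_p(z)=\eta_p(z_n)\cdot 1_{e_n+p^cM_*(\cO_p)}(z).
\end{equation}

Let $g\in G(\A_f^p)$. Let $K_H^p\subset gK^pg^{-1}$ be an open compact subgroup of $H(\A_f^p)$ fixing $\Phi^p$, on which $\nu\equiv1\bmod\ff$ and $\eta'(\det h_2)=1$. Put $K_H=K_H^pK_{H,\beta}$. The map $h\mapsto hgu_\beta$ from $Y_H(K_H)$ to $Y_G(K)$ is proper. For $j\in J$ and $\eta$ of conductor dividing $\ff p^{c+\beta}$, define
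\begin{equation}\label{eq:J}
\cJ(\chi)=\lambda(\tau)^\beta\int_{Y_H(K_H)}\xi^\circ\cdot\big\langle(gu_\beta)^*\phi,\ f_j(c_F\Eis_\Phi^{dk})\big\rangle .
\end{equation}
Here $f_j$ is regarded as a linear map $\mathrm{Sym}^{dk}\to V_\lambda$. For odd $n$, the group $K_{H,\beta}$ acts on $\Phi_p$ by $\eta_p\circ\nu^{-1}$, so the integrand does descend to $Y_H(K_H)$.

\begin{proposition}\label{prop:measure}
There is $\mu\in\cO[[\cG_\ff]]$ with $\int\widehat\chi\,d\mu=\cJ(\chi)$ for all these $\chi$.
\end{proposition}

\begin{proof}
Let $R$ be the image of $\cO[[\cG_\ff]]$ in $\prod_\chi\overline\Q_p$, the product being over the finitely many $\chi$ in question. By the Iwahori decomposition, $\cV$ is spanned by evaluations at points $g_0he^X$ with $h\in K_{H,0}$ and $X\in p^c\fu(\cO_p)$. Hence $\lambda(\tau)^\beta(gu_\beta)^*\phi$ has coefficients in the lattice $\cV_\beta=\lambda(\tau)^\beta u_\beta\cV$, which is spanned by the $\ev_x$ with
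\[
x=g_0he^X,\qquad h\in K_{H,0},\qquad X\equiv X_0\bmod p^{c+\beta}.
\]

Consider the pairings on $\cV_\beta\times\mathrm{Meas}(M_*(\cO_p),\cO)$ given by
\[
B_\chi(\ev_x,\mathsf m)=\int\Phi_p(z)f_j(x,z)\,d\mathsf m(z).
\]
We claim that the tuple $B=(B_\chi)_\chi$ takes values in $R$. Put $j_0=\min J$ and $\varrho=\det(X,z)$. For odd $n$ we have $\varrho\equiv z_n\bmod p^{c+\beta}$, and for even $n$ we have $\varrho\equiv1$. So \eqref{eq:cell} gives
\[
\Phi_p(z)f_j(x,z)=\Phi_p^0(z)\,f_{j_0}(x,z)\,\Nm(\varrho)^{-j_0}\cdot\widehat\chi(\varrho),
\]
where $\Phi_p^0$ is $\Phi_p$ for $\eta=1$. The factor before $\widehat\chi(\varrho)$ is integral and independent of $\chi$. This proves the claim.

By \eqref{eq:equiv}, $B$ transforms under $K_{H,\beta}$ by the character $h\mapsto[\nu(h)]\,\widehat{\chi'}(\det h_2)\in R^\times$. This character extends to $H(F)\backslash H(\A)/H(F_\infty)^\circ$, and multiplication by it trivialises the associated local system. Thus cup product with $\mathcal E$ through $B$, followed by integration, gives an element of $R$. By Proposition \ref{prop:eis}, its $\chi$-component is $\cJ(\chi)$. Take $\mu$ to be any lift.
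\end{proof}

\section{Values of the measures as Bump--Friedberg integrals}\label{sec:global}

Let $\phi=[\varphi]/\Theta$, with $\varphi$ and $\Phi$ pure tensors. At a finite prime $\fq$, for $W$ in the Whittaker model $\cW(\Pi_\fq)$, put
\[
Z_\fq(W\otimes\check\Phi)=\int_{N_H\backslash H(F_\fq)}W(h)\,\check\Phi(e_n^\vee h)\,\xi(h)\,|\det h_*|\,|\det h_1|^{s_1}|\det h_2|^{s_2}\,dh .
\]
This converges for $s_1,s_2$ of large real part, and is rational in the $\Nm\fq^{-s_i}$ \cite{BF,Mat}.

At a real place, our chosen cocycle, realised in $\cW(\Pi_v)$, gives a closed $V_\lambda^\vee$-valued $q$-form $\omega_v$ on $\GL_n(\R)^+/\mathrm{SO}(n)\R_{>0}$. We call it a \emph{Whittaker form}. The orbit $\cY$ of $H'(\R)^\circ$ through the base point has dimension $q$. Put
\begin{equation}\label{eq:Ij}
I_j(\omega_v)=\int_{N_{H'}(\Z)\backslash\cY}\langle\omega_v,f_j(\cdot,e_n)\rangle .
\end{equation}
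Absolute convergence is proved in \S\ref{sec:asymp}.

The four components of $H(F_v)$ contribute equally to the integral below provided two sign conditions hold. The reflection $\mathrm{diag}(-1,1,\dots,1)$ acts on the orientation of $\cY$ by $(-1)^{m+1}$ and on $f_j$ by $(-1)^j$. So the first condition is
\begin{equation}\label{eq:sign}
\sgn_v\chi=(-1)^{m+1}\epsilon'_v,
\end{equation}
where $\epsilon'_v$ is the sign of the cocycle. For even $n$, any sign of $\chi$ can be accommodated by choosing the cocycle. For odd $n$, the action of $-1$ gives $\epsilon'_v=(-1)^{m+e+w/2}$. Then \eqref{eq:sign} says that $|\cdot|^{w/2+1}\sgn^e\chi_v$ is $x\mapsto x^{k+1}$, which is the condition for $\chi$ to be critical.

The second condition comes from a reflection in $M_2$, and prescribes $\eta'_v(-1)\sgn_v\chi$. We fix $\sgn\chi$, and impose this condition on $\eta'$.

\begin{proposition}\label{prop:global}
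Under these sign conditions,
\[
\cJ(\chi)=\frac{C_0\,\lambda(\tau)^\beta}{\vol(K_H)}\cdot\prod_{v\mid\infty}\frac{\Gamma(k+a)}{(2\pi i)^k}I_j(\omega_v)\cdot\prod_\fq Z_\fq\big(W_{gu_\beta\varphi,\fq}\otimes\check\Phi_\fq\big)\Big|_{s_1=s_2=0}.
\]
Here $C_0\ne0$ depends only on $\Theta$ and the Haar measures, and the last product is defined by analytic continuation.
\end{proposition}

\begin{proof}
Cusp forms decrease rapidly, so \eqref{eq:J} may be computed with differential forms. Replace the factor $\|eh_\infty\|^{-s}$ in \eqref{eq:eis} by the $\R_{>0}$-invariant factor
\[
|\det h_1|^{s_1}|\det h_2|^{s_2}\|eh_\infty\|^{-d(as_1+ms_2)} .
\]
The integral becomes an entire function of $(s_1,s_2)$. For large real parts, unfold the sum over $e$, and then apply the unfolding of Bump--Friedberg \cite{BF}, \cite[\S\S4--5]{Mat}. This replaces the cusp form by its Whittaker function, $e$ by $e_n^\vee$, and $H(F)$ by $N_H(\A)$. The finite part is $\vol(K_H)^{-1}\prod_\fq Z_\fq$.

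At infinity write $h_v=c_vn_vh'_v$, with $c_v>0$ central, $n_v$ in the last column of $N_H$, and $h'_v\in H'(\R)^\circ$. Put $t_v=c_v^2/\sum c_{v'}^2$, a point of the standard simplex. Then
\[
z(e_n^\vee)=(t_vn_ve_n)_v,\qquad \upsilon(e_n^\vee)=\pm\, dt\prod_v t_v^{a-1}\,dn_v .
\]
As $\upsilon$ has top degree in $(t,n)$, only the restriction of $\omega_v$ to $\cY$ contributes. By \S\ref{sec:asymp}, the archimedean integral is holomorphic near $\{\mathrm{Re}(s_i)\ge0\}$. At the origin it is $\prod_vI_j(\omega_v)$ times Dirichlet's integral
\[
\int\prod_vt_v^{k+a-1}\,dt=\Gamma(k+a)^d/\Gamma(dk+da).
\]
The denominator cancels the factorial in \eqref{eq:eis}. The archimedean factor is non-zero by Theorem \ref{thm:arch} below, so the finite part is holomorphic at the origin.
\end{proof}

\section{Local zeta integrals}\label{sec:local}

We work at a finite prime, with local field $E$, integers $\cO_E$ and $\pi=\Pi_\fq$.

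\subsection{The Fourier variable}
Locally constant functions of $Y\in\Hom(M_1,M_2)$ act on $\pi$ by Fourier transform, in such a way that $e^X$ acts as the function $\psi(\tr XY)$. Let $y$ be the $a\times a$ matrix equal to $Y$ for even $n$, and obtained by appending to $Y$ the row $e\in M_*^\vee$ for odd $n$. Then locally constant functions of $y$ act on $\pi\otimes\cS(M_*^\vee)$.

\begin{lemma}\label{lem:support}
For $\Psi\in C_c^\infty(E^\times)$, the function $\Psi(\det y)$ multiplies $W(h)\check\Phi(e_n^\vee h)$ by $\Psi(\nu(h))$.
\end{lemma}

\begin{proof}
If $X$ is upper triangular, then $e^X\in N$ and $W(e^X)=\psi(\sum X_{ii})W(1)$. So the functional $W\otimes\check\Phi\mapsto W(1)\check\Phi(e_n^\vee)$ is supported on the unipotent upper-triangular $y$, where $\det y=1$. Translation by $h$ multiplies $\det y$ by $\nu(h)$.
\end{proof}

\subsection{Primes away from $p$}

\begin{lemma}\label{lem:tame}\leavevmode
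\begin{enumerate}
\item[(i)] If all data are unramified, the spherical vector $\mathsf v^\circ=W^\circ\otimes1_{M_*^\vee(\cO_E)}$ gives
\[
Z(\mathsf v^\circ)=L(\pi\times\chi,s_a+s_1)\,L(\wedge^2\pi\times\chi',1+s_1+s_2).
\]
\item[(ii)] Let $\pi,\chi',\psi$ be unramified, and $\fq\mid\ff$. Let $\mathsf e$ be the characteristic function of $y\equiv1\bmod\ff$, and $K'$ its stabiliser in $H(\cO_E)$. For $\chi$ of conductor dividing $\ff$,
\[
[H(\cO_E):K']\cdot Z(\mathsf e\mathsf v^\circ)=L(\wedge^2\pi\times\chi',1+s_1+s_2).
\]
\item[(iii)] For any $\pi,\chi',\psi$, there is an algebraic vector $W\otimes\check\Phi$ whose integral is a fixed non-zero multiple of $L(\pi\times\chi,s_a+s_1)$ for all unramified $\chi$. If $\omega_\pi\chi'^m$ is ramified, we may take $\Phi(0)=\check\Phi(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the unramified computation of \cite{BF}.

(ii) The vector $\mathsf v^\circ$ is supported on integral $y$, and $H(\cO_E)$ is transitive on $y\in\GL_a(\cO_E)$. Hence
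\[
\sum_{h\in H(\cO_E)/K'}\xi(h)\,h\,\mathsf e\mathsf v^\circ=(\chi^{-1}1_{\cO_E^\times})(\det y)\cdot\mathsf v^\circ .
\]
Apply $Z$ and Lemma \ref{lem:support}. The right side gives the part of the integral in (i), for $\chi=1$, on which $|\nu(h)|=1$. This is the constant term in $\Nm\fq^{-s_1}$ for fixed $s_1+s_2$.

(iii) A suitable translate $W_1$ of the new vector \cite{Mat2} satisfies, up to a non-zero constant,
\[
\int_{E^\times}W_1(\mathrm{diag}(x,1,\dots,1))\chi(x)|x|^{1-m+s_1}\,d^\times x=L(\pi\times\chi,s_a+s_1).
\]
For $i<n$, integrating against a Schwartz function on the $(i+1)$-th column of $N$ multiplies $W|_{\GL_i}$ by an arbitrary Schwartz function of the last row. Define $W_2,\dots,W_{n-1}$ successively in this way, using characteristic functions of small neighbourhoods of $e_i^\vee$. Let $\check\Phi$ be such a function for $e_n^\vee$.

By smoothness, each cut-off reduces the integral over $H\cap\GL_i$ to one over $H\cap\GL_{i-1}$. The modulus characters contribute $|x|^{1-a}$ in total, and $|\det h_*|$ contributes $|x|^{a-m}$. So $Z(W_{n-1}\otimes\check\Phi)$ is a positive multiple of the displayed integral.

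Finally, we may project $\check\Phi$ to the eigenspace of $\cO_E^\times$ dictated by the central character, without changing $Z$. If $\omega_\pi\chi'^m$ is ramified, functions in that eigenspace vanish at $0$ and have integral zero.
\end{proof}

\subsection{Primes above $p$}
By second adjointness, the refinement gives a surjection $\Ind_{P^-}^G(\sigma\otimes\sigma')\to\pi$, which we choose over $\overline\Q$. For $\Phi_1\in\cS(\fu)$ and $\mathsf v\in\sigma\otimes\sigma'$, consider the section supported on $P^-\exp(\fu)$ whose value at $e^X$ is $\Phi_1(X)\mathsf v$. Let $W_{\Phi_1,\mathsf v}$ be the Whittaker function of its image.

For odd $n$, define a Schwartz function on $a\times a$ matrices by $\mathbf\Phi(X,z)=\Phi_1(X)\Phi(z)$. For even $n$, put $\mathbf\Phi=\Phi_1$ and regard $\Phi$ as fixed.

\begin{proposition}\label{prop:p}
Let $\chi'$ be unramified. There is a linear form $\ell$ on $\sigma\otimes\sigma'$, independent of $\chi$ and depending rationally on $\chi'|\cdot|^{s_1+s_2}$, such that for $\mathbf\Phi$ supported in $\GL_a(\cO_E)$,
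\[
Z(W_{\Phi_1,\mathsf v}\otimes\check\Phi)=\gamma(\sigma\times\chi,\psi,s_a+s_1)^{-1}\int\mathbf\Phi(x)\,\chi(\det x)^{-1}\,\ell(\sigma(x)^{-1}\mathsf v)\,dx .
\]
The form $\ell$ is not identically zero, provided $\Phi$ is suitably chosen when $n$ is even.
\end{proposition}

\begin{proof}
Put $\check{\mathbf\Phi}(y)=\int\mathbf\Phi(x)\psi(-\tr xy)\,dx$, and regard $Z$ as a function of $\check{\mathbf\Phi}\otimes\mathsf v$. Functions of $y$ act by multiplication, and $h_1\in\GL(M_1)$ acts by
\[
\check{\mathbf\Phi}(y)\otimes\mathsf v\longmapsto|\det h_1|^{m/2}\,\check{\mathbf\Phi}(yh_1)\otimes\sigma(h_1)\mathsf v .
\]
Work in the domain of convergence. For $\check{\mathbf\Phi}\in C_c^\infty(\GL_a(E))$, equivariance and Frobenius reciprocity give a linear form $\ell$ with
\begin{equation}\label{eq:GJ}
Z=\int_{\GL_a(E)}\check{\mathbf\Phi}(y)\,\ell(\sigma(y)\mathsf v)\,\chi(\det y)|\det y|^{s_a+s_1+\frac{a-1}2}\,d^\times y .
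\end{equation}
By Lemma \ref{lem:support}, $\ell$ depends only on $\chi'|\cdot|^{s_1+s_2}$. It depends rationally, because $Z$ does.

Decomposing according to $|\det y|$, the same lemma extends \eqref{eq:GJ} to all Schwartz functions. Since $\check{\mathbf\Phi}$ is left-invariant under an open compact subgroup, we may average $\ell$ over that subgroup. So \eqref{eq:GJ} is a Godement--Jacquet integral for $\sigma\times\chi$, and its functional equation \cite{GJ} gives the stated formula.

Suppose $\ell$ vanishes identically, for every $\Phi$. View $Z$, for $\chi=1$, as an equivariant distribution on pairs $(A,e)$, where $A\subset M^\vee=M_1^\vee\oplus M_2^\vee$ has dimension $a$ and $0\ne e\in M_*^\vee$. It is non-zero by the proof of Lemma \ref{lem:tame}(iii). By \eqref{eq:GJ}, it is supported on the finitely many $H$-orbits with $A\cap M_2^\vee\ne0$. For such $A$, put
\[
A_0=\bigoplus_i(A\cap M_i^\vee)\ne0,\qquad A_1=\bigoplus_i\mathrm{pr}_i(A)\ne M^\vee .
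\]

If $e\in A_1$, consider the elements of $H$ fixing $A_1$ pointwise. They induce the whole unipotent group $\Hom(M^\vee/A_1,A_1/A)$ on $M^\vee/A$, and include the scalars on a graded complement of $A_1$.

If $e\notin A_1$, consider those fixing $e$ and acting trivially on $M^\vee/A_0$. They induce the whole of $\Hom(A/A_0,A_0)$ on $A$, and include the scalars on $A_0$.

In either case, an equivariant functional on the fibre factors through a Jacquet module of $\sigma\otimes\sigma'$, on which these scalars have finitely many eigencharacters. The character $|\det h_1|^{s_1}|\det h_2|^{s_2}$ varies non-trivially with $(s_1,s_2)$ on these scalars. So no such functional exists for generic $(s_1,s_2)$, a contradiction.
\end{proof}

\section{The factor at infinity}\label{sec:infinity}

In this section $G=\GL_n(\R)$, and $\pi$ is any representation \eqref{eq:pi}. The freedom in the middle weight is needed for the induction. We write $f_j=f_j(\cdot,e_n)$.

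\begin{theorem}\label{thm:arch}
Let $\omega$ be a Whittaker form for $\pi$ whose class is a non-zero $\mathrm O(n)$-eigenvector. There is a constant $C_\omega\ne0$ such that, for $-\lambda_a\le j\le-\lambda_{a+1}$,
\[
\frac{\Gamma(k+a)}{(2\pi i)^k}\,I_j(\omega)=C_\omega\prod_{i=1}^a\frac{\Gamma(\lambda_i+a+1-i+j)}{(2\pi i)^{\lambda_i+a+1-i+j}} .
\]
\end{theorem}

\subsection{Asymptotics}\label{sec:asymp}
Use the simple roots $y_1,\dots,y_{n-1}$ as coordinates on the positive diagonal matrices with last entry $1$. Let $\fr$ be the nilradical of the parabolic of type $(1,n-1)$. Put $\kappa_{2i}=iw$, $\kappa_{2i+1}=iw+l_a$, and
\[
\lambda^\flat=(\lambda_1,\dots,\lambda_{a-1},\lambda_{a+1}-1,\dots,\lambda_n-1).
\]
This weight of $\GL_{n-1}$ satisfies the condition of \S\ref{sec:coh}, with $w-1$ for $w$. A superscript $\flat$ will denote objects for the lower right $\GL_{n-1}$.

\begin{lemma}\label{lem:asymp}
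Let $W\in\cW(\pi)$.
\begin{enumerate}
\item[(i)] For all $\varepsilon,A>0$ we have $W(y)\ll\delta_B^{1/2}(y)\prod_iy_i^{\kappa_i-\varepsilon}(1+y_i)^{-A}$.
\item[(ii)] The limit $W^\dagger(g)=\lim_{t\to0^+}t^{-\lambda_a-m}W(\mathrm{diag}(t,1,\dots,1)g)$ exists. The map $W\mapsto W^\dagger$ is a sum of embeddings
\[
\pi\hookrightarrow\Ind\big(|\cdot|^{l_a}\sgn^{e}\otimes\,\cW(\pi^\flat)|\det|^{1/2}\big),
\]
with $\pi^\flat$ of the form \eqref{eq:pi} for $\lambda^\flat$. There is one embedding for odd $n$, and one for each $e\in\{0,1\}$ for even $n$.
\item[(iii)] For given $\varepsilon$, the difference $W-W^\dagger$ satisfies (i) on $y_1\le1$, with $\kappa_1-\varepsilon$ replaced by a number greater than $\kappa_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two standard facts. First, consider the Jacquet module of an induced representation along a maximal parabolic. Its least exponent, and the composition factors with that exponent, are given by the formula of the geometric lemma \cite[Prop.~2.32, Thms.~3.6, 5.7]{HS}. Secondly, the least exponents bound Whittaker functions, and along each maximal parabolic there is an asymptotic expansion whose leading term factors through the Jacquet module \cite[\S15.2]{Wal}.

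The Jacquet module of $D(l_i,l_{n+1-i})$ consists of two characters, each with first exponent $l_i$. So each discrete series factor contributes to the first block either nothing, or one coordinate with exponent $l_i$, or two with total exponent $w$. For $i\le m$ we have $l_i\ge l_a$ and $l_i+l_a>w$. Hence the least exponent for a block of size $i$ is $\kappa_i$. This gives (i), the rapid decay following as usual by applying simple root vectors.

For a block of size one, the composition factors of exponent $l_a$ are the inducing representations in (ii). They are irreducible with distinct central characters, so no logarithm occurs in the leading term. Since $l_a+\frac{n-1}2=\lambda_a+m$, the limit exists.

Each of its listed components is non-zero. Indeed $L(\pi\times\sgn^e,s)$ has a pole at $s=-l_a$, and is the Mellin transform of some $W(\mathrm{diag}(x,1,\dots,1))$ against $\sgn^e|\cdot|^{s-(n-1)/2}$ \cite[Thm.~2.6]{Jac}. This proves (ii).

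The remainder in the expansion saves a positive power of $y_1$, at the cost of fixed powers of the other $y_i^{\pm1}$. On the other hand $W^\dagger$ satisfies (i), by (i) for $\pi^\flat$. A weighted geometric mean of the two bounds gives (iii).
\end{proof}

Say that a form on $\cY$ has \emph{type $j$} if its coefficients in a left-invariant frame are functions $W(h)\xi_j(h)$, with $W\in\cW(\pi)$. For example, $\langle\omega,f_j\rangle$ has type $j$. Integration over $N_{H'}(\Z)\backslash N_{H'}(\R)$ introduces the factor $\delta_{B\cap H'}^{-1}$, and on our torus
\[
\delta_B^{1/2}\delta_{B\cap H'}^{-1}=(\det h_1)^{s_a}(\det h_2)^{1-s_a}.
\]
So, up to $\varepsilon$ and rapid decay, the resulting coefficients are bounded by
\begin{equation}\label{eq:exponents}
\prod_{i\ge1}y_{2i}^{\,i}\ \prod_{i\ge0}y_{2i+1}^{\,i+1+\lambda_a+j}.
\end{equation}

For $j\ge-\lambda_a$ all these exponents are positive. Then $q$-forms of type $j$ are integrable, and the differential of a $(q-1)$-form of type $j$ has integral zero. For $j=-\lambda_a-1$ the exponent of $y_1$ is zero, and the others are still positive.

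\subsection{Variation in $j$}
For $f\in V_\lambda$ and $u\in U(\fg)$, put
\[
\omega_f=\langle\omega,f\rangle,\qquad \omega_f^u=u\big|_{g=1}\langle g^*\omega,gf\rangle,
\]
where $g^*$ is pullback under left translation. The Whittaker property says that $\omega_f^{Zu}=d\psi(Z)\,\omega_f^u$ for $Z\in\mathrm{Lie}(N)$. The entries of $D$ commute, and every term of $D$ except the diagonal one contains a non-simple positive root vector. Therefore
\begin{equation}\label{eq:D}
\omega_f^D=(2\pi i)^m\omega_f .
\end{equation}

View $u$ as a distribution on $\fg$ through $\exp$. For any form $\omega$, closed or not, Cartan's formula gives
\begin{equation}\label{eq:homotopy}
dT(\omega)+T(d\omega)=\omega_f^u-\omega_{uf},\qquad T(\omega)=\int_0^1u\big|_{Z=0}\langle\iota_Z(e^{tZ})^*\omega,e^Zf\rangle\,dt .
\end{equation}
Suppose $H'$ acts on $u\otimes f$ by $\xi_j^{-1}$. The construction is equivariant, so left derivatives at $h\in H'$ can be rewritten as right derivatives. Thus all the forms in \eqref{eq:homotopy} have type $j$. For closed $\omega$ and $j\ge-\lambda_a$ we deduce
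\begin{equation}\label{eq:wigner}
\int\omega_f^u=\int\omega_{uf}.
\end{equation}

Let $j>-\lambda_a$. For even $n$, take $u=D$ and $f=f_j$. Lemma \ref{lem:capelli}(i) gives
\[
(2\pi i)^mI_j=b(j)I_{j-1}.
\]
For odd $n$, expand $\det(\partial_X,\partial_z)=D\,\partial_{z_n}+\sum_lD_l\,\partial_{z_l}$, where $l$ runs over the odd integers less than $n$. Then $[D_l,E_{ln}]=D$. Take $u=kD+\sum_lD_lE_{ln}$. We have $uf_j=b(j)f_{j-1}$ by Lemma \ref{lem:capelli}(i), and $\omega_f^u=(k+m)\omega_f^D$ since $d\psi(E_{ln})=0$. So
\[
(k+m)(2\pi i)^mI_j=b(j)I_{j-1}.
\]
In both cases the two sides of Theorem \ref{thm:arch} are multiplied by $b(j)/(2\pi i)^a\ne0$ on passing from $j-1$ to $j$. This proves the formula, and it remains to show $C_\omega\ne0$.

\subsection{The boundary term}
Put $f=f_{-\lambda_a}$, which is an eigenvector for all of $H$. For even $n$, let $T$ be the operator in \eqref{eq:homotopy} with $u=D$, and recall that $Df=0$. For odd $n$, put
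\[
T(\omega)=\frac1m\sum_l\iota_{E_{ln}}\omega_f^{D_l}.
\]
In that case the Lie derivative of $\omega_f^{D_l}$ along $E_{ln}$ is $\omega_f^{D_lE_{ln}}=\omega_f^D$, because $E_{ln}f=0$. So in both cases $T(\omega)$ has type $-\lambda_a-1$, and
\begin{equation}\label{eq:T}
dT(\omega)+T(d\omega)=\omega_f^D .
\end{equation}

Let $\omega^\dagger$ be obtained from $\omega$ by replacing each $W$ with $W^\dagger$. Apply Stokes' theorem on $y_1\ge t$ and let $t\to0$. By \eqref{eq:exponents} and Lemma \ref{lem:asymp}(iii),
\[
(2\pi i)^mI_{-\lambda_a}(\omega)=\pm\mathcal B(\omega^\dagger),\qquad \mathcal B(\omega^\dagger)=\int_{y_1=1}T(\omega^\dagger).
\]
Equation \eqref{eq:T} also holds for cochains with values in the induced representations of Lemma \ref{lem:asymp}(ii). There its right side is zero, since $\fr$ acts trivially on the left. So $\mathcal B$ kills coboundaries, and depends only on the class of $\omega^\dagger$.

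This class is non-zero in exactly one of the induced representations. For odd $n$, the embedding is an isomorphism. For even $n$, induction in stages and \cite[III.3.3]{BW} reduce the claim to $\GL_2$. There each of the two embeddings of the discrete series maps its $H^1$ onto the one-dimensional $H^1$ of the principal series, and the two targets have opposite signs.

We now choose a representative. For $g\in\GL_{n-1}$, let $\tilde g\in\GL_n$ have $a$-th row $e_1^\vee$ and remaining rows $(0,g_i)$. Identify $\fr$ with row vectors of length $n-1$, and define
\begin{equation}\label{eq:kostant}
\mathsf k:\wedge^m\fr\otimes V_\lambda\to V_{\lambda^\flat},\qquad \mathsf k(\mathbf x\otimes f')(g)=\frac{\det(g_1,\dots,g_{a-1},\mathbf x)}{\det g}\,f'(\tilde g).
\end{equation}
This map is $\GL_{n-1}$-equivariant, and has weight $\lambda_a+m$ for $\GL_1$. By Kostant's theorem it is the projection onto $H_m(\fr,V_\lambda)$, which occurs with multiplicity one.

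Use the Iwasawa coordinate $x\in\fr$ on the symmetric space. By \cite[III.3.3]{BW}, $\omega^\dagger$ is cohomologous to the form $\omega^{\mathsf k}$ given by
\[
\langle\omega^{\mathsf k},f'\rangle=\sum_{|I|=m}dx_I\wedge\big\langle\omega^\flat,\mathsf k(\mathbf x_I\otimes e^{-x}f')\big\rangle .
\]
Here $\mathbf x_I$ is the basis dual to $dx_I$, and $\omega^\flat$ is a Whittaker form for $\pi^\flat$ whose class is a non-zero $\mathrm O(n-1)$-eigenvector.

On $\cY$, the coordinate $x$ runs over $\fr\cap\mathrm{Lie}(H')$, which has dimension $m-1$. Let $\mathbf x_0=E_{13}\wedge E_{15}\wedge\dots\wedge E_{1,2m-1}$. The locus $x=0$, $y_1=1$ in $\cY$ is identified with $\cY^\flat$. As $\omega^{\mathsf k}$ has degree $m$ in $dx$, the contraction in $T$ must supply the one remaining $dx$-direction.

\subsection{Non-vanishing}
We show that $\mathcal B(\omega^{\mathsf k})$ is a non-zero multiple of some $I_j(\omega^\flat)$, with $j$ in the range of Theorem \ref{thm:arch} for $\lambda^\flat$. The theorem then follows by induction on $n$. (For $n=2$, read $I_j(\omega^\flat)$ as the pairing of two non-zero vectors in dual lines.)

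\subsubsection*{Odd $n$} At $x=0$, only $E_{1n}$ among the $E_{ln}$ has a $dx$-component. Since $D_1\in U(\fg^\flat)$, we get
\[
m\,\mathcal B(\omega^{\mathsf k})=\pm\int(\omega^\flat)_{f''}^{D_1},\qquad f''=\mathsf k(\mathbf x_0\wedge E_{1n}\otimes f).
\]
Deleting the first coordinate exchanges odd and even. So, up to signs, $g\mapsto\tilde g$ pulls $\delta_i,\Delta_1,\Delta_2$ back to $\delta_i^\flat,\Delta_2^\flat,\Delta_1^\flat$, and the numerator in \eqref{eq:kostant} is $\Delta_1^\flat$. Hence $f''=\pm f_j^\flat$, for the $j$ at which $\Delta_1^\flat$ has exponent $\lambda_m-\lambda_a+1\ge1$.

Up to sign, $D_1$ is the operator $D^\flat$ with odd and even exchanged. By Lemma \ref{lem:capelli}(i) and this symmetry, $D_1f''$ is a non-zero multiple of $f_{j+1}^\flat$. Now \eqref{eq:wigner} for $\GL_{n-1}$ shows that $\mathcal B(\omega^{\mathsf k})$ is a non-zero multiple of $I_{j+1}(\omega^\flat)$.

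\subsubsection*{Even $n$} Write $X\in\fu$ as $X_1+X'$, with $X_1\in\fr$ and $X'\in\fg^\flat$. Translation by $e^{tX}$ sends $x$ to $tX_1+\Ad(e^{tX'})x$. Therefore
\begin{gather*}
\mathcal B(\omega^{\mathsf k})=\pm\int\!\!\int_0^1D\big|_{X=0}\big\langle(e^{tX'})^*\omega^\flat,\ F(t,X)\big\rangle\,dt,\\
F(t,X)=\mathsf k\big(X_1\wedge\Ad(e^{tX'})\mathbf x_0\otimes e^Xf\big).
\end{gather*}
We have dropped a factor $e^{-tX_1}$. This is harmless, as the wedge product is already linear in $X_1$ and $D$ differentiates only once in $X_1$.

By multilinearity,
\[
\det\big(g_1,\dots,g_{m-1},X_1\wedge\Ad(e^{tX'})\mathbf x_0\big)=\pm\, t^{-1}\Delta(\tilde ge^{tX}).
\]
So Lemma \ref{lem:capelli}(ii) shows that $f''=\int_0^1D|_{X=0}F(t,X)\,dt$ is given by
\[
f''(g)=\pm\Big(\int_0^1Q(t)\frac{dt}t\Big)\frac{(\Delta_1f)(\tilde g)}{\det g}.
\]
The integral in brackets is positive. As before, $\delta_i$ and $\Delta_1$ pull back to $\pm\delta_i^\flat$ and $\pm\Delta_2^\flat$. For $m>1$, row operations show that $\delta^\flat_{m-1}$ is a non-zero multiple of $\Delta_1^\flat\Delta_2^\flat/\det$. Comparing exponents in \eqref{eq:fj}, we see that $f''$ is a non-zero multiple of $f_j^\flat$ with $j=-\lambda^\flat_m$.

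Finally, contract $(e^{tX'})^*$ to the identity as in \eqref{eq:homotopy}, leaving $F$ unchanged. By equivariance, this alters the integrand by the differential of a form of type $j$ on $\cY^\flat$, which has integral zero. Thus $\mathcal B(\omega^{\mathsf k})=\pm\int\omega^\flat_{f''}$ is a non-zero multiple of $I_j(\omega^\flat)$. This completes the proof of Theorem \ref{thm:arch}. \qed

\section{The $p$-adic $L$-function}

We now prove Theorem \ref{thmB}. Its case $\ff=1$ is Theorem \ref{thmA} for $a=\lceil n/2\rceil$.

\subsection{Test data}
Fix a sign $\epsilon$, critical if $n$ is odd, and cocycles satisfying \eqref{eq:sign}. At each $\fp\mid p$ choose an algebraic $\mathsf v_\fp$, and for even $n$ an algebraic $\Phi_\fp$, such that the rational function $\ell(\mathsf v_\fp)$ is not identically zero. After a central translation, $\Phi_p$ is supported in $M_*(\cO_p)$.

Fix a prime $\fq_0\nmid p$. By the Grunwald--Wang theorem we can choose $\eta'$ such that:
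\begin{itemize}
\item it has the signs required in \S\ref{sec:global};
\item it is unramified at $p$, and each $\ell(\mathsf v_\fp)$ is finite and non-zero at $\chi'_\fp$;
\item both $\omega_\Pi\chi'^m$ and $\omega_\Pi^2\chi'^n$ are ramified at $\fq_0$.
\end{itemize}
Let $S$ consist of $\fq_0$ and the primes away from $p$ where $\Pi$, $\eta'$ or $\psi$ is ramified.

The number $L^{(pS)}(\wedge^2\Pi\times\chi',1)$ is finite and non-zero. Indeed, Shahidi \cite{Sha} shows that neither the twisted exterior square nor the twisted symmetric square partial $L$-function vanishes at this point. Their product $L^{(pS)}(\Pi\times\Pi\chi',s)$ has no pole there, because $\omega_\Pi^2\chi'^n\ne1$.

At $S$ take the data of Lemma \ref{lem:tame}(iii), with $\Phi_{\fq_0}(0)=\check\Phi_{\fq_0}(0)=0$. At the other primes away from $p$ take spherical data. Choose $c$ so that $K_{H,0}$ fixes the $\mathsf v_\fp$, and also $\Phi_p$ if $n$ is even. At $\fp\mid p$ take the vector with Whittaker function $W_{\Phi_1,\mathsf v_\fp}$, where $\Phi_1=1_{p^c\fu(\cO_\fp)}$.

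This defines an algebraic vector $\varphi$ of some neat level $K^pK(p^c)$, with $K^p$ maximal outside $S$. Rescale $\Theta$ and the Schwartz functions once and for all, so that they satisfy the integrality conditions of \S\ref{sec:measure}.

\subsection{Interpolation}
Let $\ff$ be prime to $p$ and $S$. At the primes dividing $\ff$, replace the spherical data by the vector $\mathsf e\mathsf v^\circ$ of Lemma \ref{lem:tame}(ii). It has the form
\[
\mathsf e\mathsf v^\circ=\sum_{X\in\ff^{-1}\fu(\cO_F)/\fu(\cO_F)}c_X\,e^XW^\circ\otimes\check\Phi_\ff .
\]
The $c_X$ and the values of $\Phi_\ff$ are algebraic and $p$-integral, and both are invariant under $K'$.

For each $K'$-orbit of $X$, apply Proposition \ref{prop:measure} with $g=e^X$, taking the stabiliser of $X$ in $K'$ as the level at $\ff$. Sum these measures with coefficients $c_X$, obtaining $\mu_{\ff,\beta}\in\cO[[\cG_\ff]]$. The volume factors in Proposition \ref{prop:global} convert the sum over orbits into the sum over all $X$. So $\int\widehat\chi\,d\mu_{\ff,\beta}$ is given by that proposition, with data $\mathsf e\mathsf v^\circ$ and level $K'$ at $\ff$.

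At $p$, the vector $u_\beta\varphi$ corresponds to
\[
\Phi_1=\big(p^{dam/2}\omega_\sigma(p)\big)^\beta\cdot1_{X_0+p^{c+\beta}\fu(\cO_p)},\qquad \omega_\sigma(p)=\prod_\fp\omega_{\sigma_\fp}(p).
\]
If $\eta$ has conductor dividing $\ff p^{c+\beta}$, then by \eqref{eq:Phip} the integrand in Proposition \ref{prop:p} is constant on its support. The volume of that support is a constant times $p^{-\beta dam}$, which cancels \eqref{eq:index}.

Put $\alpha=\lambda(\tau)p^{dam/2}\omega_\sigma(p)$, so that $v_p(\alpha)=r$. Combining the above with Lemma \ref{lem:tame} and Theorem \ref{thm:arch}, we find
\begin{equation}\label{eq:final}
\int\widehat\chi\,d\mu_{\ff,\beta}=\alpha^\beta\,\cL_\ff(\chi)/\Omega^\epsilon
\end{equation}
for all $\chi\in\Crit_a(\Pi)$ of sign $\epsilon$ and conductor dividing $\ff p^{c+\beta}$. Here $1/\Omega^\epsilon$ is the product of $C_0$, the $C_{\omega_v}$, the $\ell(\mathsf v_\fp)$, the value $L^{(pS)}(\wedge^2\Pi\times\chi',1)$, and fixed local constants at $p$ and $S$. It is non-zero and independent of $\chi$, $\beta$ and $\ff$.

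The left side of \eqref{eq:final} is a pairing of algebraic classes, so $\cL_\ff(\chi)/\Omega^\epsilon$ is finite and algebraic. Multiply $\alpha^{-\beta}\mu_{\ff,\beta}$ by the idempotent for $\epsilon$, whose denominator divides $2^d$. The resulting measures satisfy the hypothesis of Lemma \ref{lem:extend}, with a constant independent of $\ff$. Project the distribution it provides to the sign $\epsilon$, and sum over the critical signs, taking the union of the sets $S$. This proves Theorem \ref{thmB}. \qed

\section{Duality}\label{sec:duality}

It remains to prove Theorem \ref{thmA} for $n=2m+1$ and $a=m$, so that $s_a=0$. The representations $\sigma_\fp'^\vee\otimes\sigma_\fp^\vee$ form a refinement of $\Pi^\vee$ of type $(m+1,m)$. It has the same slope $r$, because $\omega_\Pi$ is an algebraic Hecke character. Inversion identifies $\Crit_m(\Pi)$ with $\Crit_{m+1}(\Pi^\vee)$. Write $\cL^\vee$ for the function attached to this refinement.

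At $p$, multiplicativity of $\gamma$-factors gives
\[
\gamma(\Pi_\fp\times\chi_\fp,\psi_\fp,s)=\gamma(\sigma_\fp\times\chi_\fp,\psi_\fp,s)\,\gamma(\sigma_\fp'^\vee\times\chi_\fp^{-1},\psi_\fp^{-1},1-s)^{-1}.
\]
At a real place, extend the definition of $k_{v,i}$ to all $i\le n$. For critical $\chi$ we similarly have
\[
\gamma(\Pi_v\times\chi_v,\psi_v,0)=\prod_{i\le m}\gamma(x^{k_{v,i}},\psi_v,0)\prod_{i>m}\gamma(x^{1-k_{v,i}},\psi_v^{-1},0)^{-1},
\]
where $\gamma(x^l,\psi_v^{\pm1},0)^{-1}=2\Gamma(l)(\pm2\pi i)^{-l}$ for $l\ge1$.

Replacing $\psi^{-1}$ by $\psi$ in these formulae introduces a constant times $\widehat\chi(-1_p)^{m+1}$. The product of the $\varepsilon$-factors away from $p\infty$ is a constant times the value of $\widehat\chi$ at a fixed element. So the global functional equation takes the form
\[
\cL(\chi)=C_1\,\widehat\chi(x_0)\,\cL^\vee(\chi^{-1}),
\]
with $C_1\in\C^\times$ and $x_0\in\cG$ independent of $\chi$.

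Push the distribution already constructed for $\Pi^\vee$ forward along $x\mapsto x_0x^{-1}$, and multiply its period by $C_1$. The result has order $r$ and the required interpolation property. This completes the proof of Theorem \ref{thmA}. \qed

\end{document}
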